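\documentclass[11pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}
\newcommand{\CI}{C_{\mathrm{I}}}
\newcommand{\CS}{C_{\mathrm{Sh}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}[1]{\mathbf{1}\{#1\}}
\newcommand{\snr}{\mathsf{SNR}}
\newcommand{\Var}{\operatorname{Var}}
\allowdisplaybreaks

\begin{document}
\title{The Essential Interactive Capacity of Every Memoryless Channel, up to a Universal Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The essential interactive capacity is the largest rate at which arbitrary two-party protocols can be simulated over a noisy channel by a deterministic scheme with a fixed order of speakers. For binary symmetric channels it is known to be proportional to the Shannon capacity. We determine it, up to a universal constant factor, for every memoryless channel with arbitrary alphabets. It is of the order of $\sup\sum_k\frac1k I(S_k;Y|S^{k-1})$, where the input to a single channel use is a function of independent fair bits $S_1,S_2,\ldots$. Without the weights $1/k$ this is the Shannon capacity. The converse allows noiseless feedback and shared randomness, so these resources never gain more than a constant factor. The worst ratio of interactive to Shannon capacity among channels with $q$ inputs is $\Theta(\log\log q/\log q)$. We also show that the essential interactive capacity of the Gaussian channel is $(1+o(1))\log\log\snr$ at high SNR, and that the distribution of the information density does not determine the interactive capacity to within any constant factor.
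\end{abstract}

\section{Introduction}
When Alice sends Bob a message over a memoryless channel, the best rate is given by an optimization over one channel use. Shannon's formula applies to every channel. It makes no difference whether information trickles in or arrives in rare large bursts, because Alice knows her whole message in advance and can fill any opportunity with useful bits.

In a conversation she cannot. Her next bit may depend on Bob's last one, and so on for the length of the exchange. Schulman \cite{S92,S96} showed that such a protocol can nevertheless be simulated over a binary symmetric channel (BSC) at a constant fraction of the Shannon capacity. Ben-Yishai, Kim, Ordentlich and Shayevitz \cite{BKOS} defined the \emph{essential interactive capacity}, which depends on the channel alone. They proved that it lies between $0.0302$ and $1/2$ times the Shannon capacity for all binary memoryless symmetric (BMS) channels.

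Beyond binary inputs, the way in which information arrives starts to matter. Suppose that one channel use carries a million bits without error, and that the speaker changes after every bit of the protocol. Alice has only one bit that she is sure Bob needs. She can spend the rest of the symbol on conditional answers, as a correspondence chess player does when writing ``if you take the pawn, I move the rook.'' The number of contingencies doubles with each reply, so a million bits cover about twenty exchanges. The $k$th entry of her list is needed with probability about $1/k$.

This suggests giving the $k$th bit carried by a channel use the value $1/k$. We prove that this valuation yields the interactive capacity of every memoryless channel, up to a factor that does not depend on the channel.

Section~\ref{sec:form} gives the definitions, Section~\ref{sec:main} states the results, and Section~\ref{sec:prior} relates them to earlier work. After the preliminaries of Section~\ref{sec:prelim}, the converse is proved in Section~\ref{sec:upper}. The coding scheme is described in Section~\ref{sec:scheme}, analyzed in Section~\ref{sec:analysis}, and made deterministic in Section~\ref{sec:det}, which completes the proof of the main theorem. Section~\ref{sec:large} gives sharper bounds for channels of large capacity.

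\section{Problem Formulation}\label{sec:form}
\subsection{Protocols and the Essential Interactive Capacity}
We use the definitions of \cite{BKOS}, without the restriction to binary channel inputs. A length-$n$ protocol consists of three functions on binary strings of length less than $n$. The speaker function $\psi$ is known to both parties. The bit-valued functions $\phi^A$ and $\phi^B$ are known only to Alice and only to Bob, respectively. The transcript $\tau\in\{0,1\}^n$ is defined by
\[
\tau_i=\begin{cases}\phi^A(\tau^{i-1})&\text{if }\psi(\tau^{i-1})=\text{Alice},\\ \phi^B(\tau^{i-1})&\text{if }\psi(\tau^{i-1})=\text{Bob}.\end{cases}
\]
The protocol is \emph{bit-vs.-bit} if the speakers alternate.

A coding scheme uses the channel $N$ times, with the sender of each use fixed in advance (the schedule may depend on $\psi$). Each input is a deterministic function of the sender's part of the protocol and of the outputs that the sender has received. The error probability $P_e$ is the probability that some party fails to output $\tau$. A rate $R$ is achievable if there are schemes with $\liminf n/N\ge R$ whose maximal error probability over length-$n$ protocols tends to zero. The \emph{essential interactive capacity} $\CI$ is the supremum of the achievable rates.

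The converse applies to a more generous quantity $\CI^+\ge\CI$. In its definition only bit-vs.-bit protocols must be simulated, the parties have shared and private randomness, and both see every channel output. The sender of each use may be chosen as a function of the earlier outputs and the shared randomness.

\subsection{Channel Models}
A memoryless channel $W$ assigns to each input $x$ in an arbitrary alphabet $\mathcal X$ a law $W_x$ on a standard Borel output space. The same channel is used in both directions, with independent noise in different uses. Its Shannon capacity is $\CS$. Logarithms are to base $2$ unless written $\ln$.

The Gaussian channel adds standard normal noise to an input in $[-\sqrt{\snr},\sqrt{\snr}]$.

\section{Main Contribution}\label{sec:main}
\begin{definition}[Harmonic capacity]
Let $S_1,S_2,\ldots$ be independent fair bits. Define
\begin{equation}\label{eq:Lambda}
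\Lambda(W)=\sup_{K,\;F:\{0,1\}^K\to\mathcal X}\ \sum_{k=1}^K\frac1k\,I(S_k;Y|S^{k-1}),
\end{equation}
where $Y$ is the output of one use of $W$ with input $X=F(S^K)$.
\end{definition}

\begin{theorem}\label{thm:main}
There are universal constants $0<c<c'<\infty$ such that every memoryless channel satisfies
\[
c\,\Lambda(W)\le \CI(W)\le \CI^+(W)\le c'\Lambda(W).
\]
\end{theorem}

We write $\lesssim$, $\gtrsim$ and $\asymp$ for relations that hold up to universal positive factors. The mutual informations in \eqref{eq:Lambda} are at most one each, and their sum is at most $\CS$. Hence
\begin{equation}\label{eq:logC}
\Lambda\lesssim\log(1+\CS).
\end{equation}
The theorem also shows how far the proportionality found in \cite{S96,BKOS} extends.

\begin{corollary}\label{cor:q}
For $q\ge2$, the infimum of $\CI/\CS$ over channels with $q$ inputs and positive capacity is $\asymp\log\log(2q)/\log(2q)$.
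\end{corollary}

For channels of large capacity, we obtain the upper bound in \eqref{eq:logC} for $\CI$ with the best leading constant.

\begin{theorem}\label{thm:large}
For every memoryless channel and every integer $m\ge3$,
\begin{equation}\label{eq:large}
\CI\le m\,(1+9\cdot2^{-m}\CS).
\end{equation}
In particular, $\CI<\CS/2$ whenever $25\le\CS<\infty$. For the Gaussian channel, as $\snr\to\infty$,
\[
\log\log\snr-O(1)\le\CI\le\log\log\snr+\log\log\log\snr+O(1).
\]
\end{theorem}

One might hope to replace \eqref{eq:Lambda} by the expectation of some function of the information density. The next result rules this out.

\begin{theorem}\label{thm:spectrum}
There are pairs of discrete memoryless channels, with the same input alphabet, whose essential interactive capacities differ by an arbitrarily large factor, although the uniform input achieves capacity for both and gives the same distribution of the information density.
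\end{theorem}

The proof of Theorem~\ref{thm:main} passes through three auxiliary quantities. The Hellinger diameter $\eta$ measures how fast single bits can be sent. A functional $B$ measures the value of large bursts of information. A functional $\Gamma$ bounds the progress that one channel use can make along a random path in a tree, whatever has been communicated before. We prove
\begin{equation}\label{eq:cycle}
\max(\Lambda,\CI^+)\lesssim\Gamma\lesssim\eta+B\lesssim\min(\Lambda,\CI).
\end{equation}

The difficulty in the converse is that one use can reveal up to $\CS$ useful bits, if earlier uses have prepared the ground. We handle this with a potential that multiplies the two parties' uncertainties at each step of the path. The difficulty in the coding scheme is that bursts may occur on many scales, at times unknown to the sender. We use a superposition code for the list of conditional answers, and a rewinding procedure that can absorb bursts of any size.

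\section{Connections to the Existing Work}\label{sec:prior}
Most quantitative results on interactive capacity concern binary channels. Kol and Raz \cite{KR} separated interactive from Shannon capacity for the BSC with crossover probability $\varepsilon\to0$. Haeupler \cite{H14} achieved rate $1-O(\sqrt\varepsilon)$ for alternating protocols. His schemes also apply to larger alphabets, when the protocol is written in the alphabet of the channel. Efremenko, Kol, Paramonov and Saxena \cite{EKPS} showed that arbitrary speaking orders keep the rate bounded away from one. For a fixed noise level, Aggarwal and Mukherjee \cite{AM} improved the constant of \cite{BKOS} to $0.052$ on the binary erasure channel, and noted that a characterization for general discrete memoryless channels is open. Restricted classes of protocols can be simulated at or near the Shannon capacity \cite{HV,BKOsS}.

The authors of \cite{BKOS} asked for a fixed channel on which the bound $\CI\le\CS/2$ can be improved. Theorem~\ref{thm:large} improves it for every channel of finite capacity at least $25$. It does not answer the question for binary inputs, which is the setting of that paper.

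The idea that skipping a round requires an exponentially longer message comes from the study of pointer chasing \cite{NW,Yeh,MYZ}. Pointer jumping is also the hard instance in \cite{KR}. Braverman, Efremenko, Gelles and Haeupler \cite{BEGH} use it, together with the transmission of whole subtrees, for noisy star networks. Yehudayoff \cite{Yeh} showed the benefit of a quadratic divergence in such arguments. These results do not identify the rate that a general noisy channel can sustain.

Several of our tools are standard. Tree codes and the pebble that moves on the protocol tree are due to Schulman \cite{S96}. Superposition coding is due to Cover \cite{Cover}, and its use for prioritized data appears in \cite{PET}. The supermartingale in Lemma~\ref{lem:hell} belongs to the theory of Hellinger processes \cite[Ch.~IV]{JS}. Extracting a short seed from the channel noise follows \cite{BKOS}. Finally, $\eta$ is comparable to the strong data processing constant of the channel \cite{OP}, and the quantities $I(S^k;Y)$ are related to the $F_I$-curves of \cite{CPW}. In \eqref{eq:Lambda}, however, one encoder must serve all $k$ at once.

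\section{Preliminaries}\label{sec:prelim}
Let $H^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$ and
\[
\eta=\sup_{x,x'}H^2(W_x,W_{x'})\in[0,2].
\]
In statements about one channel use, the input $X$ and all auxiliary variables take finitely many values, and $Y$ depends on the auxiliary variables only through $X$. All conditional laws of $Y$ then have densities $p(y|\cdot)$ with respect to a common measure. The information density is $\imath(U;Y)=\log[p(Y|U)/p(Y)]$.

Put $Z=2^{-\imath(U;Y)/2}$. Then $\E Z^2\le1$, and $2-2\E Z=\E H^2(P_{Y|U},P_Y)$. By the joint convexity of $H^2$,
\begin{equation}\label{eq:Z}
\E(1-Z)^2\le2-2\E Z\le\eta .
\end{equation}

Now let $a=(a_1,\ldots,a_K)$ be bits with an arbitrary joint law, and let $X=F(a)$. Set $p_j=\Pr(a_j=1|a^{j-1})$, $p'_j=\Pr(a_j=1|a^{j-1},Y)$ and
\begin{equation}\label{eq:delta}
\delta_j=1-\sqrt{p_jp_j'}-\sqrt{(1-p_j)(1-p_j')}\in[0,1].
\end{equation}
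The usual comparison of total variation and Hellinger distance gives
\begin{equation}\label{eq:tv}
(p_j-p_j')^2\le2\delta_j.
\end{equation}
The next lemma says that $Y$ can move many of these conditional probabilities only when the information density is large.

\begin{lemma}\label{lem:hell}
Let $\rho$ be a stopping time for the sequence $a$, let $U=a^\rho$, and let $A=\sum_{j\le\rho}\delta_j$. Then $\E\min(A,1)\le5\eta$, and for every $\kappa\ge1$,
\[
\Pr(A>\kappa)\le\Pr(\imath(U;Y)\ge\kappa)+\eta\,2^{-\kappa/2}.
\]
\end{lemma}
\begin{proof}
Let $Z_j=\sqrt{P(a^j)/P(a^j|Y)}$, so that $Z_\rho=Z$. Since $\E[Z_j|a^{j-1},Y]=Z_{j-1}(1-\delta_j)$, the process $Z_j\exp(\sum_{i\le j}\delta_i)$ is a supermartingale. Thus $\E Ze^A\le1$, and \eqref{eq:Z} gives
\[
\E[Z(e^A-1)]\le\eta/2,\qquad\Pr(Z<1/2)\le4\eta .
\]
The first claim follows from $\min(A,1)\le\ind{Z<1/2}+2Z(e^A-1)$. If $A>\kappa$ and $\imath(U;Y)<\kappa$, then $Z(e^A-1)\ge2^{\kappa/2}/2$. Markov's inequality gives the second claim.
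\end{proof}

We use tree codes of distance $1/2$ in the following form.

\begin{lemma}[Schulman \cite{S96}]\label{lem:tree}
There is a universal integer $c_0$ with the following property. For all $\mu,J\ge1$, one can assign a label of $c_0(\mu+1)$ bits to every sequence of at most $J$ symbols from an alphabet of size $2^{\mu+1}$, so that if two sequences of length $t$ first differ at position $s$, then their prefixes of lengths $s,\ldots,t$ have different labels in at least half of these positions.
\end{lemma}

Fix a universal integer $r_0\ge8$ such that $c_0L^2<2^L$ for all $L\ge2^{r_0}$, and write
\[
L_r=2^r,\qquad\kappa_r=4^{L_r}.
\]

\begin{definition}[Chains and bursts]\label{def:B}
A \emph{chain} consists of random variables $U_{r_0-1},U_{r_0},\ldots,U_{r_1}$, each a function of the next, jointly distributed with an input $X$. Its burst probabilities and its value are
\[
p_r=\Pr\left(\log\frac{p(Y|U_r)}{p(Y|U_{r-1})}\ge\kappa_r\right),\qquad\lambda=\sum_{r=r_0}^{r_1}L_rp_r .
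\]
Let $B$ be the supremum of $\lambda$ over all chains.
\end{definition}

A burst at layer $r$ is more than enough to carry all conditional answers for $L_r$ steps of a protocol.

\section{The Upper Bound}\label{sec:upper}
Consider the complete binary tree of depth $D$. Vertices are binary strings, $|v|$ is the level of $v$, and vertices are ordered level by level. Let $a=(a_v)$ and $b=(b_v)$ assign a bit to every internal vertex. They determine a path
\[
v_0=\text{root},\qquad v_{d+1}=v_d\text{ followed by }a_{v_d}\oplus b_{v_d}.
\]
We write $a_{<v}$ for the labels of \emph{all} vertices preceding $v$. Whether $v$ lies on the path is determined by $(a_{<v},b_{<v})$.

\begin{definition}\label{def:Gamma}
Let $a$ and $b$ have arbitrary laws, let $X=F(a)$, and let $b$ be independent of $(a,Y)$. Define $\delta_v$ by \eqref{eq:delta} for the sequence $a$, and let $g_v=\Var(b_v|b_{<v})\le1/4$. Set
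\[
\Gamma=\sup\E\sum_{d<D}g_{v_d}\delta_{v_d},
\]
where the supremum is over $D$, the two laws, and $F$.
\end{definition}

\begin{lemma}\label{lem:conv}
$\CI^+\le64\,\Gamma$ and $\Lambda\le32\,\Gamma$.
\end{lemma}
\begin{proof}
Give Alice and Bob independent uniform labelings $a$ and $b$. In the protocol, Alice announces $a_{v_d}$ and then Bob announces $b_{v_d}$, for $d=0,\ldots,D-1$. It is bit-vs.-bit and has length $2D$.

Take a scheme of length $N$, and fix its random strings so that its average error probability is at most $P_e$. Given $Y^{t-1}$, the next input is a function of one party's labeling. By Bayes' rule and induction, $a$ and $b$ are independent given $Y^t$, for every $t$. Define
\[
f_v^t=\Var(a_v|a_{<v},Y^t),\qquad g_v^t=\Var(b_v|b_{<v},Y^t),\qquad\Psi_t=\E\sum_{d<D}f^t_{v_d}g^t_{v_d}.
\]
Then $\Psi_0=D/16$. The conditional variance of a bit is at most the conditional error probability of any estimate of it. Bob's output and the event $\{v_d=v\}$ are determined by $(a_{<v},b,Y^N)$, and conditioning on $b$ does not change $f_v^N$. Hence $\E f^N_{v_d}\le P_e$, and $\Psi_N\le DP_e/4$.

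Suppose that, given $Y^{t-1}$, Alice is the sender at time $t$. Then $b$ is conditionally independent of $(a,Y_t)$, so $g_v^t=g_v^{t-1}$. With $p_v^t=\Pr(a_v=1|a_{<v},Y^t)$, we have
\[
\E[f_v^{t-1}-f_v^t\mid a_{<v},b,Y^{t-1}]=\E[(p_v^t-p_v^{t-1})^2\mid a_{<v},b,Y^{t-1}].
\]
Multiply by $g_v^{t-1}\ind{v\text{ is on the path}}$, which is determined by the conditioning, and sum over $v$. By \eqref{eq:tv} and Definition~\ref{def:Gamma}, applied to the laws given $Y^{t-1}$, the expected decrease of the potential is at most $2\Gamma$. The case where Bob sends is symmetric. Therefore $D(1/16-P_e/4)\le2\Gamma N$, which proves the first claim.

For the second claim, let $a$ and $b$ be uniform, and let $S_k$ be the label $a_v$ of the $k$th vertex $v$. Given $(a,Y)$, this vertex is on the path with probability $2^{-|v|}\ge1/k$, and $g_v=1/4$. The binary entropy function satisfies $1-h(p)\le(2p-1)^2$, so $I(S_k;Y|S^{k-1})\le8\E\delta_v$ by \eqref{eq:tv}. Summing over $k$ gives the claim.
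\end{proof}

The next lemma is the main step of the converse. It builds a chain from arbitrary laws of $a$ and $b$, by cutting the tree at levels where the uncertainty accumulated along the path doubles.

\begin{lemma}\label{lem:key}
$\Gamma\lesssim\eta+B$.
\end{lemma}
\begin{proof}
In the setting of Definition~\ref{def:Gamma}, let $G_d=\sum_{j<d}g_{v_j}$. For $r\ge r_0-1$, let $d_r$ be the first $d$ with $G_d\ge6L_r$, or $D$ if there is none. The event $\{d_r=d\}$ is determined by the labels of $a$ and $b$ at levels less than $d$. Also $G_{d_r}\le6L_r+1/4$. For $r\ge r_0$, put
\[
Q_r=\sum_{d_r\le d<d_{r+1}}g_{v_d}\delta_{v_d},\qquad
A_r=\sum_{v:\ d_{r-1}\le|v|<d_{r+1}}\delta_v,\qquad A=\sum_v\delta_v .
\]
The last two sums include vertices off the path. By Lemma~\ref{lem:hell}, $\E\min(A,1)\le5\eta$. The levels $d<d_{r_0}$ contribute at most $(6L_{r_0}+1)\min(A,1)$ to the sum defining $\Gamma$, and this has expectation $\lesssim\eta$. We split each remaining term $Q_r$ according to the size of $A_r$.

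\emph{The case $A_r>\kappa_r$.} We always have $Q_r\le7L_r$. Condition on $b$; this does not change the law of $(a,Y)$. Each $d_r$ is now a stopping level for $a$. Let $V_r$ be the string of labels of $a$ at levels less than $d_r$. Then $V_r$ is a function of $V_{r+1}$. Lemma~\ref{lem:hell}, applied conditionally on $V_{r-1}$ to the remaining labels, gives
\[
\Pr(A_r>\kappa_r\mid b)\le\Pr\left(\log\frac{p(Y|V_{r+1})}{p(Y|V_{r-1})}\ge\kappa_r\,\middle|\,b\right)+\eta2^{-\kappa_r/2}.
\]
Set $U_r=V_{r+1}$ for even $r$ and $U_r=V_r$ for odd $r$. This is a chain, and for even $r$ the first term on the right is its burst probability $p_r$. Exchanging the parities handles odd $r$. Averaging over $b$, we obtain
\begin{equation}\label{eq:big}
\sum_r\E[Q_r\ind{A_r>\kappa_r}]\le14B+7\eta\sum_rL_r2^{-\kappa_r/2}.
\end{equation}

\emph{The case $A_r\le\kappa_r$.} Write $\sigma=d_{r-1}$. For $|v|\ge\sigma$, let $A^v$ be the sum of $\delta_u$ over the vertices $u\le v$ with $|u|\ge\sigma$. Let $\mathcal E_v$ be the event that $v$ is on the path and $G_{|v|}-G_\sigma\ge3L_r-1/4$. Every vertex contributing to $Q_r$ satisfies $\mathcal E_v$ and $A^v\le A_r$. Thus
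\[
Q_r\ind{A_r\le\kappa_r}\le\frac14\sum_{|v|\ge\sigma}\delta_v\ind{A^v\le\kappa_r}\ind{\mathcal E_v}.
\]
Condition on $a$, $Y$, $\sigma$ and the labels of $b$ at levels less than $\sigma$. This fixes all $\delta_v$ and $A^v$. For $v$ to be on the path, each proper ancestor $u$ of $v$ with $|u|\ge\sigma$ must have a prescribed label $b_u=\beta_u$. Now
\[
\Pr(b_u=\beta_u|b_{<u})\le1-g_u\le e^{-g_u}.
\]
Revealing the remaining labels of $b$ in order shows that $\prod_u\ind{b_u=\beta_u}e^{g_u}$ has conditional expectation at most one. By Markov's inequality, $\mathcal E_v$ has conditional probability at most $e^{1/4-3L_r}$. Moreover,
\[
\sum_{|v|\ge\sigma}\delta_v\ind{A^v\le\kappa_r}\le\min(A,\kappa_r)\le\kappa_r\min(A,1).
\]
It follows that
\begin{equation}\label{eq:small}
\E[Q_r\ind{A_r\le\kappa_r}]\le\tfrac54\,\eta\,\kappa_re^{1/4-3L_r}\le2\eta\,4^{-L_r}.
\end{equation}
Summing \eqref{eq:small} over $r$ and adding \eqref{eq:big} proves the lemma.
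\end{proof}

\section{Description of the Coding Scheme}\label{sec:scheme}
Extend the protocol indefinitely by letting Alice send zeros. A string is \emph{Alice-consistent} if it follows $\phi^A$ at all of Alice's positions, and \emph{Bob-consistent} if it follows $\phi^B$ at all of Bob's. It is a prefix of $\tau$ exactly when it is both.

Alice's \emph{table of depth $L$ at $v$} lists $\phi^A(vw)$ for $|w|<L$, level by level. It has $2^L-1$ bits, and tables of smaller depth are prefixes of it. From this table and $\phi^B$, Bob can compute the $L$ bits that follow $v$. Bob's tables are defined in the same way.

\subsection{Building blocks}
The scheme works in rounds and moves in \emph{chunks} of $\mu$ bits. A round consists of three subroutines, which together take $N_0$ channel uses in a fixed order. They may use shared randomness, drawn afresh in each round from a fixed finite distribution.
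\begin{itemize}
\item[(R1)] Bob sends $c_0(\mu+1)$ bits, with maximal error probability at most $\epsilon$.
\item[(R2)] Alice sends one bit, with maximal error probability at most $\epsilon$.
\item[(R3)] The parties run a \emph{probe}. Alice starts with a string $\hat v$, and Bob with a Bob-consistent string $v$. Bob obtains a string $z$ of $\ell$ chunks such that $vz$ is Bob-consistent. The random integer $\ell$ is bounded, has mean $\bar\ell\in[1,6]$, and has a law that does not depend on $v$, $\hat v$ or the protocol. If $\hat v=v$ is a prefix of $\tau$, then $\E[\ell\,\ind{vz\text{ is not a prefix of }\tau}]\le\epsilon$.
\end{itemize}

\subsection{The coding scheme}
Bob keeps a string $v$, initially empty, a string called the \emph{plan}, and a timer, initially zero. In each round he makes one move: he appends a chunk to $v$, deletes its last chunk (if there is one), or stays. There are $2^\mu+2\le2^{\mu+1}$ moves. His list of moves begins with a dummy ``stay.'' A round proceeds as follows.
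\begin{enumerate}
\item Using (R1), Bob sends the tree code label of his list of moves. Alice finds a list whose labels are closest in Hamming distance to all those received so far, and computes the resulting string $\hat v$.
\item Using (R2), Alice reports whether $\hat v$ is Alice-consistent.
\item The parties run the probe. If the timer is zero and Bob heard ``consistent,'' he \emph{adopts} $vz$ as his plan and sets the timer to $\ell$. Otherwise he ignores the probe.
\item If Bob heard ``inconsistent,'' he deletes a chunk. Otherwise he appends the next chunk of the plan if the timer is positive, and stays if it is zero. In all cases, a positive timer then decreases by one.
\end{enumerate}
While the timer is positive, $v$ is a prefix of the plan, and the number of chunks left in the plan is at least the timer. So the moves are well defined and $v$ stays Bob-consistent. The timer limits the time lost to a wrong plan, while preventing one corrupted report from discarding a long correct plan. After $J$ rounds, Alice and Bob output the first $n$ bits of $\hat v$ and $v$, respectively.

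\subsection{The layered code}\label{sec:layered}
Fix a chain and a block length $T$. Taking $T$ independent copies gives a chain for $T$ channel uses, and in this subsection all laws refer to that product chain. A message has $2^{L_{r_1}}-1$ bits. Its first $2^{L_r}-1$ bits form its \emph{layer-$r$ prefix}.

The random codebook is a tree. Draw one word $u_{r_0-1}$ from the law of $U_{r_0-1}$. For every layer-$r$ prefix $m$, independently draw $u_r(m)$ from the conditional law of $U_r$ given the word $u_{r-1}$ of its parent. Finally, draw an input for each full message from the conditional law of $X$ given $u_{r_1}$.

A layer-$r$ prefix $m$ \emph{passes} if
\[
p(Y|u_r(m))\ge2^{\kappa_r-1}p(Y|u_{r-1})>0,
\]
where $u_{r-1}$ is the word of its parent. The decoder finds the largest $r$ at which some prefix passes, outputs such a prefix, and sets $\hat L=L_r$. If none passes, $\hat L=0$. By the symmetry of the codebook, the law of $\hat L$ does not depend on the message.

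\section{Analysis of the Coding Scheme}\label{sec:analysis}
\begin{lemma}\label{lem:pebble}
Given (R1)--(R3), the scheme achieves every rate below
\[
\frac{\mu}{N_0}\left(1-\frac{\Pr(\ell=0)}{\bar\ell}-80\epsilon\right).
\]
\end{lemma}
\begin{proof}
Let $\Phi(v)$ be the number of initial chunks of $v$ that agree with $\tau$, minus the number of its remaining chunks. A move changes $\Phi$ by at most one. Call a round
\begin{itemize}
\item \emph{bad} if $\hat v\ne v$ or Alice's report is received incorrectly;
\item \emph{empty} if Bob adopts a plan with $\ell=0$;
\item \emph{misled} if the timer is positive at the start of step 4 and the plan is not a prefix of $\tau$.
\end{itemize}
An empty round leaves $\Phi$ unchanged. In a round of none of these types, Bob deletes a chunk if $v$ is wrong and appends a correct chunk otherwise, so $\Phi$ increases. At the end,
\begin{equation}\label{eq:Phi}
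\Phi(v)\ge J-\#\text{empty}-2\,\#\text{bad}-2\,\#\text{misled}.
\end{equation}
By the Azuma--Hoeffding inequality, each sum of bounded variables below is within $o(J)$ of the sum of its conditional means, with probability tending to one uniformly over protocols. We omit the $o(J)$ terms.

At most $\epsilon J$ labels are received incorrectly. Suppose that Alice's list in round $t$ first differs from Bob's at position $s$. By Lemma~\ref{lem:tree}, at least a quarter of the labels in rounds $s,\ldots,t$ were received incorrectly. Take the last round with a wrong list, remove its interval, and repeat. This covers all such rounds by disjoint intervals, of total length at most $4\epsilon J$. Adding the errors in (R2) gives $\#\text{bad}\le5\epsilon J$.

Whether a round is bad, and whether Bob adopts a plan in it, are decided before its probe. The values of $\ell$ in adoption rounds sum to at most $J+\max\ell$. So there are at most $J/\bar\ell$ adoptions, and $\#\text{empty}\le J\Pr(\ell=0)/\bar\ell$.

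A wrong plan misleads $\ell$ rounds. Plans adopted in bad rounds account for at most $\bar\ell\cdot5\epsilon J\le30\epsilon J$ of them. At any other adoption, $\hat v=v$ is a prefix of $\tau$, so by (R3) these plans account for at most $\epsilon J$. Now \eqref{eq:Phi} gives
\[
\Phi(v)\ge J\bigl(1-\Pr(\ell=0)/\bar\ell-72\epsilon\bigr).
\]
Alice's final list agrees with Bob's except in its last $4\epsilon J$ moves, so $\Phi(\hat v)\ge\Phi(v)-8\epsilon J$. Both outputs are correct once both potentials are at least $n/\mu$.
\end{proof}

\begin{lemma}\label{lem:eta}
$\CI\gtrsim\eta$ and $\Lambda\ge\eta/4$.
\end{lemma}
\begin{proof}
Assume $\eta>0$, and choose inputs $x,x'$ with $H^2(W_x,W_{x'})\ge\eta/2$. Repeating $x$ or $x'$ for $T$ uses conveys a bit with error probability at most $(1-\eta/4)^T$, by the Bhattacharyya bound. Take $\mu=\ell=1$, and let the probe send Alice's table of depth one. This implements (R1)--(R3) deterministically, with $\epsilon=1/400$ and $N_0\lesssim1/\eta$. Lemma~\ref{lem:pebble} gives the first claim.

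For the second, let $S_1$ choose between any two inputs $x,x'$, and let $P_Y$ be the output law. Relative entropy dominates $H^2$, and $H$ is a metric. Hence
\[
I(S_1;Y)\ge\tfrac12H^2(W_x,P_Y)+\tfrac12H^2(W_{x'},P_Y)\ge\tfrac14H^2(W_x,W_{x'}).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:burst}
If some chain has value $\lambda>0$, then the scheme achieves rate $10^{-5}\lambda$ using shared randomness.
\end{lemma}
\begin{proof}
\emph{Block length.} Let $\mathcal R=\{r:p_r\ge\lambda/L_r^2\}$. The other layers contribute at most $\lambda\sum_r1/L_r\le\lambda/2$ to the value. Let $s$ maximize $p_r$ over $\mathcal R$, and take $T=\max(1,\lfloor1/(2p_s)\rfloor)$. Then $1/4\le Tp_s\le1$, and therefore
\begin{equation}\label{eq:T}
L_s/4\le T\lambda\le L_s^2 .
\end{equation}

\emph{Wrong prefixes.} The word of a wrong prefix is independent of $Y$ given the word of its parent. Given $Y$ and that parent word, $p(Y|u_r(m))$ has mean $p(Y|u_{r-1})$. So the prefix passes with probability at most $2^{1-\kappa_r}$. A union bound gives
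\begin{equation}\label{eq:false}
\sum_rL_r\Pr(\text{a wrong prefix passes at layer }r)\le\sum_{r\ge r_0}L_r2^{2^{L_r}-\kappa_r}<10^{-6}.
\end{equation}

\emph{The correct prefix.} For $r\in\mathcal R$, the correct prefix passes with probability at least $Tp_r/4$. This is clear if $T=1$. Otherwise $Tp_r\le1/2$, and the log-likelihood ratio in the test is a sum of $T$ independent terms $\imath_t$ with $\E2^{-\imath_t}\le1$. Each of the $T$ events
\[
\Bigl\{\imath_t\ge\kappa_r,\ \sum_{t'\ne t}\imath_{t'}\ge-1\Bigr\}
\]
implies passing and has probability at least $p_r/2$. Any two occur together with probability at most $p_r^2$. Their union has probability at least $Tp_r/2-(Tp_r)^2/2\ge Tp_r/4$.

Since the $L_r$ double, $\hat L$ is at least half the sum of $L_r$ over the layers at which the correct prefix passes. Thus $\E\hat L\ge T\lambda/16$.

\emph{The subroutines.} Let $\mu=\lfloor T\lambda/48\rfloor$. By \eqref{eq:T}, $\mu\ge1$ and $\mu\ge T\lambda/96$. In the probe, Alice sends her table of depth $L_{r_1}$ at $\hat v$ with the layered code. Bob uses the decoded table to compute $\lfloor\hat L/\mu\rfloor$ chunks after $v$. This number has mean at least two. He discards the result with an independent coin whose bias makes $\bar\ell=2$. By \eqref{eq:false}, (R3) holds with $\epsilon=1/400$.

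By \eqref{eq:T} and the choice of $r_0$, a layer-$s$ prefix holds $c_0(\mu+1)$ bits. For (R1) and (R2), place the message in this prefix and send it with $128$ independent codebooks. The receiver takes any prefix that passes at layer $s$ in some repetition. The error probability is at most $(15/16)^{128}+128\cdot10^{-6}<1/400$.

We have $N_0=257T$. Lemma~\ref{lem:pebble} gives every rate below $0.3\mu/(257T)$, which exceeds $10^{-5}\lambda$.
\end{proof}

The same code, with $T=1$, supplies a good encoder for \eqref{eq:Lambda}.

\begin{lemma}\label{lem:BLambda}
$B\le120\,\Lambda$.
\end{lemma}
\begin{proof}
Fix a chain, and send a uniform message $S^K$ with the layered code for $T=1$. Let $\mathcal C$ be the codebook and $\mathcal C_r$ its words up to layer $r$. Each realization of $\mathcal C$ is an admissible map $F$. Summation by parts gives
\begin{equation}\label{eq:parts}
\Lambda\ge\sum_{k\le K}\frac{I(S^k;Y|\mathcal C)}{k(k+1)} .
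\end{equation}
Denote the words of the transmitted message by $U_j$. Let $\mathcal E_r$ be the event that $p(Y|U_r)\ge2^{\kappa_r/2}p(Y|U_j)$ for all $j<r$. A burst at layer $r$ implies $\mathcal E_r$ unless $p(Y|U_j)>2^{\kappa_r/2}p(Y|U_{r-1})$ for some $j<r$. Applying \eqref{eq:Z} conditionally on $U_j$, and then Markov's inequality, we get
\[
\Pr(\mathcal E_r)\ge p_r-r\eta\,(2^{\kappa_r/4}-1)^{-2}.
\]

Given $(Y,\mathcal C_r)$, the posterior probability of a layer-$r$ prefix $m$ is proportional to $p(Y|u_r(m))$. Condition on the message, its words and $Y$. If a wrong $m$ shares its ancestors with the true prefix exactly up to layer $j$, then $p(Y|u_r(m))$ has mean $p(Y|U_j)$. On $\mathcal E_r$, the sum of these means is at most $2^{2^{L_r}-\kappa_r/2}p(Y|U_r)\le p(Y|U_r)/2$. Hence, with probability at least $\Pr(\mathcal E_r)/2$, the posterior has an atom of mass at least $1/2$.

When this happens, the posterior entropy of $S^k$ is at most $1+k/2$, for every $k<2^{L_r}$. For $2^{L_{r-1}}\le k<2^{L_r}$ we obtain
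\[
I(S^k;Y|\mathcal C)\ge I(S^k;Y,\mathcal C_r)\ge\frac12\Bigl(\frac k2-1\Bigr)\Pr(\mathcal E_r)\ge\frac{k+1}8\Pr(\mathcal E_r).
\]
These values of $k$ contribute at least $L_r\Pr(\mathcal E_r)/24$ to \eqref{eq:parts}. The ranges are disjoint for different $r$, so $24\Lambda\ge\lambda-\eta$. Now use $\eta\le4\Lambda$.
\end{proof}

\section{A Deterministic Coding Scheme}\label{sec:det}
\begin{lemma}\label{lem:det}
Suppose that some $W_x$ is not a point mass. If the scheme of Section~\ref{sec:scheme} achieves rate $R>0$ with shared randomness, then $\CI\ge R/4$.
\end{lemma}
\begin{proof}
The scheme can simulate a protocol in which only Alice speaks, and feedback does not increase the Shannon capacity. So $R\le\CS$, and there are block codes of rate $R/2$ with exponentially small maximal error probability.

Cut the transcript into $m=\lceil n/n_0\rceil$ segments of length $n_0=\lceil n^{1/3}\rceil$. A \emph{seed} is the shared randomness needed to run the scheme on a protocol of length $n_0$. It consists of $O(n_0)$ samples from a fixed finite distribution. Thus $\lceil\log n\rceil$ independent seeds can be generated, to within total variation $o(1)$, from $O(n_0\log^2n)$ fair bits.

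To obtain these bits, Alice repeatedly sends $x$. Bob tests each output for membership in a set of probability strictly between zero and one, and applies von Neumann's procedure \cite{vN}. He sends the resulting bits to Alice with a block code. This takes $o(n)$ channel uses and fails with probability $o(1)$.

The parties treat the segments in order. In their $i$th attempt at a segment, they run the scheme with the $i$th seed, starting from the prefix already accepted. Bob then sends his estimate, and a bit saying whether it is Bob-consistent, with the code of rate $R/2$. Alice accepts if it is consistent for both parties, and reports her decision in $\lceil\log^2n\rceil$ uses. An attempt takes $(3+o(1))n_0/R$ uses, in an order that does not depend on the protocol. With probability $1-o(1)$, all verification messages in the first $2m$ attempts arrive correctly.

It remains to count attempts when the seeds are exact and verification is error-free. Only correct segments are then accepted, so the protocol simulated for each segment is fixed in advance. Assign independent noise in advance to every pair of a segment and an attempt number. For a given segment, the attempts fail independently, each with probability at most some $\gamma_n\to0$. Therefore the probability that some segment exhausts the seeds is at most $m\gamma_n^{\log n}=o(1)$, and the expected total number of failed attempts is $o(m)$. Neither estimate needs independence between segments. By Markov's inequality, $\lceil4m/3\rceil$ attempts suffice with probability $1-o(1)$. Allocating this many gives rate $R/4$.
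\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemmas~\ref{lem:conv}, \ref{lem:key}, \ref{lem:eta} and~\ref{lem:BLambda} give $\CI^+\lesssim\Lambda\asymp\eta+B$ for every channel. If some $W_x$ is not a point mass, Lemmas~\ref{lem:eta}, \ref{lem:burst} and~\ref{lem:det} give $\CI\gtrsim\eta+B$. This completes \eqref{eq:cycle}.

Otherwise the channel is deterministic. If it has one possible output, all the quantities vanish. If it has at least $2^k$ outputs, $k\ge1$, let $L=\lfloor\log(k+1)\rfloor$. Alice sends a table of depth $L$, Bob returns the next $L$ bits of the transcript, and they repeat. The rate is $L/2$. Taking $k$ as large as possible gives $\CI\gtrsim\log(1+\CS)\gtrsim\Lambda$, by \eqref{eq:logC}.
\end{proof}

\begin{remark}
Restricting \eqref{eq:Lambda} to a fixed $K$ loses at most $\CS/K$. Indeed, the later terms sum to at most $\CS/K$. The first $K$ terms form a positive combination of the $I(S^k;Y)$, so they are convex in $P_{X|S^K}$, and deterministic maps of $S^K$ suffice. For a discrete channel, $\Lambda$ can therefore be approximated by a finite search.
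\end{remark}

\section{Channels of Large Capacity: A Proof of Theorem~\ref{thm:large}}\label{sec:large}
\subsection{The upper bound}
Let $M=2^m$, and consider the complete $M$-ary tree of even depth $D$, ordered level by level. Each internal vertex $v$ has an independent uniform label $z_v$ that selects a child. Alice owns the even levels and Bob the odd ones. The protocol announces the labels along the selected path $v_0,v_1,\ldots$, and has length $mD$.

Take a scheme of length $N$, and give both parties all outputs. As before, their labelings are independent given $Y^t$. Hence
\[
\pi_v^t(j)=\Pr(z_v=j\mid z_{<v},Y^t)
\]
depends only on $Y^t$ and the earlier labels of the owner of $v$. It is unchanged by conditioning on all labels of the other party.

Call the edge $(v,j)$ \emph{exposed} from the first time at which $\pi_v^t(j)>4/M$. Let $\xi_d\in\{1,\ldots,N,\infty\}$ be the exposure time of the path edge leaving $v_d$. Let
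\[
\bar\xi_d=\max\{\xi_i:\ i<d,\ d-i\text{ odd}\},\qquad\bar\xi_0=0 .
\]
This is the time by which all the other party's edges leading to $v_d$ are exposed. Level $d$ is \emph{early} if $\xi_d\le\min(\bar\xi_d,N)$.

\emph{All path edges are exposed with probability at least $1-5P_e$.} Condition on Bob's labels and $Y^N$, which fix his estimated path. Reveal Alice's labels in order. Stop just before the first of her edges $(u,j)$ on this path for which $\pi_u^N(j)\le1/2$, if there is one. Given that we stop, Bob's estimate is wrong with probability at least $1/2$. So we stop with probability at most $2P_e$. The same holds with the parties exchanged. If neither procedure stops and both estimates are right, every path edge is exposed, because $4/M\le1/2$.

\emph{If all path edges are exposed, at least $(D-N)/2$ levels are early.} We always have $\bar\xi_{d+2}\ge\bar\xi_d$. If neither $d$ nor $d+1$ is early, then
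\[
\bar\xi_{d+2}\ge\xi_{d+1}>\bar\xi_{d+1}\ge\xi_d>\bar\xi_d ,
\]
so $\bar\xi_{d+2}\ge\bar\xi_d+2$. Sum over even $d$ and use $\bar\xi_D\le N$.

\emph{The expected number of early levels is at most $4.5N\CS/M$.} Fix $v$ at level $d$, and let $R_t=M\pi_v^t(z_v)$. Then $R_0=1$. The ratio $R_t/R_{t-1}$ is the likelihood ratio of $Y_t$ with and without knowledge of $z_v$, given $(z_{<v},Y^{t-1})$. In the filtration generated by $(z_{\le v},Y^t)$, it follows that $\ln R_t$ is a submartingale and $1/R_t$ is a supermartingale.

On the event $\{v_d=v\}$, which is known at time zero, $\sigma=\min(\bar\xi_d,N)$ and $\rho=\min(\xi_d,\sigma)$ are stopping times. The function $\ln u+1/u-1$ is nonnegative, and exceeds $\ln4-3/4$ for $u>4$. Optional stopping gives
\begin{align}
(\ln4-\tfrac34)\Pr(v_d=v,\ d\text{ is early})
&\le\E\bigl[\ind{v_d=v}(\ln R_\rho+1/R_\rho-1)\bigr]\notag\\
&\le\E\bigl[\ind{v_d=v}\ln R_\sigma\bigr]\notag\\
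&=\ln2\sum_{t=1}^N\E\bigl[\ind{v_d=v,\ \bar\xi_d\ge t}\,\Delta_v^t\bigr].\label{eq:early}
\end{align}
Here $\Delta_v^t\ge0$ is the mutual information between $z_v$ and $Y_t$ given the realized values of $(z_{<v},Y^{t-1})$. It depends only on $Y^{t-1}$ and the labels of the owner of $v$.

Condition on these, and reveal the other party's labels in order. The event in \eqref{eq:early} requires that one of that party's edges leading to $v$ is unexposed at time $t-1$, and that all these edges are selected. Whether an edge $(u,j)$ is exposed is known before $z_u$ is revealed. The first unexposed edge is selected with probability at most $4/M$. So the $t$th expectation in \eqref{eq:early} is at most $(4/M)\E\Delta_v^t$. By the chain rule,
\[
\sum_t\sum_v\E\Delta_v^t=I(z;Y^N)\le N\CS .
\]
Since $4\ln2/(\ln4-3/4)<4.5$, the claim follows.

The three claims give $(1-5P_e)(D-N)\le9N\CS/M$ for $P_e<1/5$, which proves \eqref{eq:large}. With $m=10$, the bound is below $\CS/2$ for $\CS\ge25$. With $m=\lceil\log(\CS\log\CS)\rceil$, it is $\log\CS+\log\log\CS+O(1)$. The Gaussian upper bound follows from $\CS\le\frac12\log(1+\snr)$.

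\subsection{The Gaussian lower bound}
Let $k=\lfloor\frac14\log\snr\rfloor$. With $2^k$ equally spaced inputs, one use carries $k$ bits with error probability at most $e^{-\sqrt{\snr}/2}$. Let $L=\lfloor\log k\rfloor-1$. One symbol then holds $L$ transcript bits together with a table of depth $L$.

The probe consists of $2L+1$ alternating symbols. Alice starts by sending her table at $\hat v$. On receiving a symbol, a party appends any transcript bits in it and uses the table to compute $L$ more. The reply consists of these $L$ new bits and that party's own table at the new position. Bob ends with one chunk of $\mu=(2L+1)L$ bits. He recomputes his own bits in it from left to right, to ensure Bob-consistency.

For large $\snr$, (R1) and (R2) take one symbol each. Thus $N_0=2L+3$, $\ell=1$ and $\epsilon=(2L+1)e^{-\sqrt{\snr}/2}$, and no randomness is used. Lemma~\ref{lem:pebble} gives $\CI\ge L-1-o(1)=\log\log\snr-O(1)$. \qed

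The upper bound used the channel only through $I(z;Y^N)\le N\CS$. The Gaussian result therefore also holds under an average power constraint.

\section{Concluding Remarks}
Up to a universal factor, interaction changes Shannon's formula by discounting the $k$th bit of each channel use by $1/k$. This holds both under the restrictive definition of \cite{BKOS} and with feedback and shared randomness.

The constants in Theorem~\ref{thm:main} are far apart, and the scheme is not computationally efficient. For BMS channels, the numerical bounds of \cite{BKOS,AM} are much better than ours. Our results do not decide whether $\CI=\CS/2$ for a given noisy binary-input channel. It would also be interesting to extend \eqref{eq:Lambda} to links that differ in the two directions, and to general two-way channels.

\appendices
\section{Proof of Corollary~\ref{cor:q}}
The noiseless $q$-ary channel gives the upper bound, by Theorem~\ref{thm:main} and \eqref{eq:logC}.

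For the lower bound, let the law of $X$ be the average of a capacity-achieving law and the uniform law. Then $I(X;Y)\ge\CS/2$ by concavity, and $\imath=\imath(X;Y)\le k$, where $k=\log(2q)$. With $t=2^\imath$,
\[
I(X;Y)=\E_{P_X\times P_Y}\bigl[t\log t-(t-1)\log e\bigr].
\]
Write $\kappa=\kappa_{r_0}$, a universal constant. The integrand is $\lesssim(\sqrt t-1)^2$ for $t\le2^\kappa$, and is at most $t\log t$ for $t\ge1$. Since $H^2(P_{XY},P_X\times P_Y)\le\eta$,
\[
I(X;Y)\lesssim\eta+\E[\imath\,\ind{\imath\ge\kappa}].
\]
For $u\ge\kappa$, take the largest $r$ with $\kappa_r\le u$. Then $L_r>(\log u)/4$. The chain with $U_r=X$ and constant earlier variables shows that $\Pr(\imath\ge u)\le4B/\log u$. Integrating up to $u=k$ gives
\[
\CS\lesssim\eta+\frac{k}{\log k}B\lesssim\frac{k}{\log k}\,\CI .
\]

\section{Proof of Theorem~\ref{thm:spectrum}}
Fix a positive integer $R$, and write $\mathsf H(k)=\sum_{j\le k}1/j$. Set $k_0=0$, and choose $k_1<\cdots<k_R$ with $\mathsf H(k_r)\ge R(5+2k_{r-1})$. Both channels have input $x\in\mathbb F_2^{k_R}$. Each selects state $r$ with probability $1/\mathsf H(k_r)$ and reveals it to the receiver. With the remaining probability it erases the input.

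In state $r$, the first channel outputs the first $k_r$ bits of $x$. The second outputs $(G,Gx)$, where $G$ is a uniformly random $k_r\times k_R$ matrix of full rank. In both channels the uniform input achieves capacity, and gives information density $k_r$ in state $r$ and zero on an erasure.

For the first channel, $X=S^{k_R}$ gives $\Lambda\ge R$. By Theorem~\ref{thm:main}, it suffices to show that $\Lambda\le2$ for the second.

Fix $F$. By summation by parts, the objective in \eqref{eq:Lambda} equals $\sum_rV_r/\mathsf H(k_r)$, where
\[
V_r=\sum_{k\ge1}\frac{I(S^k;GX|G)}{k(k+1)}
\]
is evaluated in state $r$. The terms with $k>k_r$ sum to at most one.

Let $k\le k_r$. Classify $X$ according to whether $-\log P_X(X)$ is less than $2k_{r-1}$, lies in $[2k_{r-1},2k_r)$, or is at least $2k_r$. Let $w_r$ be the probability of the middle class, so that $\sum_rw_r\le1$. Conditioning on the class reduces the mutual information by at most $\log3$. The first class has at most $2^{2k_{r-1}}$ inputs, so it contributes at most $2k_{r-1}$. The middle class contributes at most $kw_r$.

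For the third class, let $\nu(s)$ be the probability that $S^k=s$ and $X$ is in this class. Conditioned on that event, $X$ has collision probability at most $2^{-2k_r}/\nu(s)$. Two distinct inputs have the same image under $G$ with probability at most $2^{-k_r}$. Entropy dominates collision entropy, so Jensen's inequality gives
\[
k_r-H(GX\mid G,\,S^k=s,\,\text{third class})\le\log\Bigl(1+\frac{2^{-k_r}}{\nu(s)}\Bigr)\le\frac{2\cdot2^{-k_r}}{\nu(s)} .
\]
Multiplying by $\nu(s)$ and summing over $s$ shows that the third class contributes at most $2$.

Hence $I(S^k;GX|G)\le4+2k_{r-1}+kw_r$, and $V_r\le5+2k_{r-1}+w_r\mathsf H(k_r)$. It follows that $\sum_rV_r/\mathsf H(k_r)\le1+\sum_rw_r\le2$.

\end{document}
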